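\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\fL}{\mathfrak L}\newcommand{\fS}{\mathfrak S}
\newcommand{\Fr}{\mathrm{Fr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\title{Ramanujan complexes and cosystolic expansion\\ in the top dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kaufman, Kazhdan and Lubotzky obtained bounded degree topological expanders as skeletons of Ramanujan complexes, and conjectured that the Ramanujan complexes themselves are cocycle expanders. Their method and its successors lose the top dimension. We prove the conjecture for the complexes that come from sufficiently ramified division algebras over function fields. The result holds in every dimension $d\ge2$, for every residue field, and with one constant for all abelian coefficient groups. The proof places the complex inside a projective moduli space of shtukas, and rests on a Lefschetz hyperplane theorem that survives the deletion of a small set of vertices.
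\end{abstract}

\section{Introduction}

A graph is an expander when every function on its vertices that is almost locally constant is close to a constant. For a simplicial complex one asks, in the same way, that a cochain with a small coboundary be close to a cocycle. This is \emph{cocycle expansion}. If in addition all non-trivial cocycles are large, one speaks of \emph{cosystolic expansion}. Over $\F_2$ it implies Gromov's topological overlapping property \cite{Gr,DKW}. The definitions are recalled in Section~\ref{s:exp}.

The first bounded degree examples beyond graphs were found by Kaufman, Kazhdan and Lubotzky \cite{KKL}. They are the $2$-skeletons of $3$-dimensional Ramanujan complexes over a large residue field. Evra and Kaufman \cite{EK} treated the $(d-1)$-skeletons of $d$-dimensional complexes for all $d$. Kaufman and Mass \cite{KM} and Dikstein and Dinur \cite{DD} allowed arbitrary coefficients and improved the constants. Bounded degree coboundary expanders have since been obtained in dimension two \cite{CL}, and announced in all dimensions \cite{OAI}.

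None of these results gives the expansion of the last coboundary map $\delta:C^{d-1}\to C^d$ of a $d$-dimensional Ramanujan complex. To fill a small coboundary $\beta$, the local-to-global method uses the equation $\delta\beta=0$, and in the top dimension this equation says nothing. So the following question remained. A positive answer is conjectured in \cite[Section II]{KKL}.

\begin{question}\label{q:main}
Are the $d$-dimensional Ramanujan complexes, with all their faces, cocycle expanders?
\end{question}

Let $d\ge2$ and $n=d+1$. Let $K$ be a global function field with constant field $\F_q$, and let $v$ be a place of degree one, so that $F=K_v=\F_q((t))$. Let $D$ be a central division algebra of degree $n$ over $K$ that splits at $v$. Call $D$ \emph{sufficiently ramified} if
\begin{equation}\label{e:ram}
\sum_y\,[\,m\operatorname{inv}_yD\,]>2(n-1)\qquad\text{for all }0<m<n,
\end{equation}
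where $y$ runs over the places of $K$ and $[\,\cdot\,]$ is the representative in $[0,1)$. For example, $D$ may have invariant $1/n$ at $2n-1$ places and $-1/n$ at $2n-1$ others. The condition also holds whenever $D_y$ is a division algebra at more than $2n(n-1)$ places.

Let $\cO\subset D$ be a maximal order over the ring of functions regular outside $v$. Its normalizer $\Gamma_0\subset D^\times/K^\times$ is a cocompact lattice in $PGL_n(F)$, and acts on the $d$-dimensional Bruhat--Tits building $\cB$. For a non-zero effective divisor $J$ prime to $v$, the group $\Gamma(J)=\ker(\cO^\times\to(\cO/J\cO)^\times)$ is a normal subgroup of finite index in $\Gamma_0$. A \emph{congruence quotient} is a complex $\Gamma\backslash\cB$, where $\Gamma(J)\subseteq\Gamma\subseteq\Gamma_0$ for some $J$, and each $1\neq\gamma\in\Gamma$ moves each vertex a distance at least $3$. Suppose that $D_y$ is a division algebra wherever $D$ ramifies, and that $J$ is prime to these places. Then these quotients are Ramanujan complexes \cite{LSV1,Fi}.

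\begin{thm}\label{t:main}
Let $d\ge2$, let $q$ be any prime power, and let $D$ be sufficiently ramified. There is $\epsilon>0$ such that for every congruence quotient $X$, every abelian group $M$ and every $0\le i\le d-1$:
\begin{enumerate}
\item $\|\delta\alpha\|\ge\epsilon\operatorname{dist}\big(\alpha,Z^i(X,M)\big)$ for all $\alpha\in C^i(X,M)$;
\item $\|\alpha\|\ge\epsilon$ for all $\alpha\in Z^i(X,M)\setminus B^i(X,M)$.
\end{enumerate}
\end{thm}

The main point is the case $i=d-1$ of (1), which answers Question~\ref{q:main} for these complexes. The theorem covers $M=\F_2$ for both odd and even $q$, as well as $M=\Z$. It allows $q=2$, and $X$ need not be partite.

\begin{cor}\label{c:main}
These complexes have the topological overlapping property for maps to $\R^d$, with a uniform constant. Those with $H^i(X,M)=0$ for $0<i<d$ are coboundary expanders over $M$, with a uniform constant.
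\end{cor}

The theorem has two limitations. The constant $\epsilon$ is not explicit. Also, the Cartwright--Steger algebra used in \cite{LSV2} does not satisfy \eqref{e:ram}, so we do not settle Question~\ref{q:main} for the complexes written down there. Condition \eqref{e:ram} is used once, to make a moduli space proper.

Here is the idea of the proof. We realize $X$ as the nerve of a union of flag varieties in a projective variety $Y$ of large dimension $N$. This union lies in a closed subset $Z$, the basic locus, which has the same large scale geometry as $X$. We show that $Z$ is cut out by $N-d$ ample equations. By the Lefschetz theorem, classes of degree less than $d$ on $Z$ then extend to $Y$.

A $(d-1)$-cochain with small coboundary gives a class only on the complement of a small part of $Z$. We therefore apply the Lefschetz theorem to the linear system of sections that vanish on this small part. A dimension count shows that this system is still an immersion at most points of $Z$, and the class extends to $Y\setminus B$, where $B$ is the locus at which it is not. Intersection theory shows that $B$ has codimension greater than $d$, so the class extends across $B$ as well.

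The equations of $Z$ are Hasse invariants, of the kind used by Deligne and Lusztig \cite[\S9]{DL} and by Goldring and Koskivirta \cite{GK}. Their number is governed by the dimension of Oort's central leaves \cite{Oo}. Lefschetz theorems for non-proper maps go back to Goresky and MacPherson \cite{GM}.

Sections~\ref{s:exp} and~\ref{s:van} contain preliminaries. Section~\ref{s:fill} states a filling inequality and the properties of $Y$ behind it. Section~\ref{s:proof} deduces Theorem~\ref{t:main}, and Section~\ref{s:robust} proves the filling inequality. Sections~\ref{s:var} and~\ref{s:hasse} construct $Y$.

\section{Cosystolic expansion}\label{s:exp}

Let $X$ be a finite pure $d$-dimensional simplicial complex, and $X(i)$ its set of $i$-faces. The $d$-faces are called \emph{chambers}. Give each $i$-face a weight proportional to the number of chambers containing it, with total weight $1$. For a cochain $\alpha\in C^i(X,M)$, let $\|\alpha\|$ be the weight of its support. Distances are measured in this norm. The cocycles and coboundaries are $Z^i$ and $B^i$, with $B^0$ the constants.

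The complex is an \emph{$\epsilon$-cosystolic expander} over $M$ if it satisfies (1) and (2) of Theorem~\ref{t:main}. It is a \emph{coboundary expander} if moreover $Z^i=B^i$ for $i<d$. It has the \emph{$\eta$-topological overlapping property} if, for every continuous map $X\to\R^d$, some point lies in the images of an $\eta$-fraction of the chambers.

\begin{thm}[\cite{Gr,DKW}]\label{t:overlap}
A family of $d$-dimensional $\epsilon$-cosystolic expanders over $\F_2$ of bounded degree has the $\eta$-topological overlapping property for some $\eta>0$.
\end{thm}

We work with supports instead of norms. For $S\subseteq X(0)$, let $X_S$ be the subcomplex of faces disjoint from $S$. Thus $C^*(X,X_S;M)$ consists of the cochains supported on faces that meet $S$. Call a class in $H^j(X,X_S;M)$ \emph{admissible} if $j<d$, or if $j=d$ and its image in $H^d(X,M)$ is zero.

\begin{definition}\label{d:fill}
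$X$ is \emph{$c$-fillable} if every $S\subseteq X(0)$ with $|S|\le|X(0)|/c$ lies in a set $S'$, with $|S'|\le c|S|$, that has the following property. For every finite abelian group $M$ and every $j\le d$, all admissible classes in $H^j(X,X_S;M)$ vanish in $H^j(X,X_{S'};M)$.
\end{definition}

\section{Vanishing theorems}\label{s:van}

Varieties are over $k=\overline{\F}_q$, of characteristic $p$, and may be reducible. Cohomology with finite coefficients is \'etale cohomology.

We use the perverse $t$-structure on complexes of $\F_\ell$-sheaves, for any prime $\ell$, including $\ell=p$. It is defined on complexes that need not be constructible, and its truncations preserve bounded constructible complexes \cite{Ga}. The following facts are known.
\begin{itemize}
\item On a local complete intersection of pure dimension $N$, the constant sheaf lies in ${}^pD^{\ge N}$. See \cite[III.6.5]{KW}, and \cite[Theorem 1.6]{Ca} for $\ell=p$.
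\item If $\psi$ is quasi-finite, then $R\psi_*$ preserves ${}^pD^{\ge N}$.
\item If $U$ is affine and $\mathcal K\in{}^pD^{\ge N}$ is bounded and constructible, then $H^j_c(U,\mathcal K)=0$ for $j<N$. This is Artin vanishing. See \cite[\S4.1]{BBD}, and \cite[Theorem 5.3]{BBLSZ} for $\ell=p$.
\end{itemize}

\begin{lemma}\label{l:lef}
Let $Y$ be a local complete intersection of pure dimension $N$, and $M$ a finite abelian group.
\begin{enumerate}
\item If $B\subset Y$ is closed, then $H^j_B(Y,M)=0$ for $j<\operatorname{codim}B$.
\item Let $\psi:Y\to\PP$ be a quasi-finite map to a projective space. Let $U\subset\PP$ be the complement of the common zeros of $r$ linear forms. Then $H^j_c(U,R\psi_*M)=0$ for $j\le N-r$.
\item If $Y$ is projective and $Z$ is the common zero set of $r$ sections of an ample line bundle, then $H^j(Y,Z;M)=0$ for $j\le N-r$.
\end{enumerate}
\end{lemma}

\begin{proof}
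By d\'evissage we may take $M=\F_\ell$. Part (1) follows from $M\in{}^pD^{\ge N}$.

For (2), put $\mathcal K=R\psi_*M\in{}^pD^{\ge N}$. It is a filtered colimit of bounded constructible complexes $\mathcal K_a$, and each map $\mathcal K_a\to\mathcal K$ factors through ${}^p\tau^{\ge N}\mathcal K_a$. Hence $H^j_c(U',\mathcal K)=0$ for $j<N$ and every affine open $U'$. Since $U$ is a union of $r$ affine open sets, the Mayer--Vietoris spectral sequence gives (2). Part (3) is the case of a closed embedding.
\end{proof}

We also need Serre vanishing uniformly over \'etale covers. The proof is Fujita's Frobenius argument \cite{Fu}.

\begin{lemma}\label{l:serre}
Let $Y_0$ be projective, $A$ an ample line bundle and $\cG$ a coherent sheaf. There is $m_0$ such that $H^i(Y,f^*(\cG\otimes A^m))=0$ for all $i>0$, all $m\ge m_0$ and all finite \'etale $f:Y\to Y_0$.
\end{lemma}

\begin{proof}
Call $\cG$ $i$-good if this holds in degree $i$. Use descending induction on $i>0$, so that all coherent sheaves are $(i+1)$-good. Then quotients and extensions of $i$-good sheaves are $i$-good.

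Now induct on the dimension of the support. After filtering $\cG$, we may assume that it is a sheaf on an integral subvariety, with canonical sheaf $\omega$. A finite sum of twists of $\omega$ maps generically onto $\cG$, so it suffices to treat $\omega$.

The trace $\mathsf F_*\omega\to\omega$ of the absolute Frobenius $\mathsf F$ is generically surjective. So its cokernel is $i$-good, and its kernel is $(i+1)$-good. Since $\mathsf F_*$ commutes with \'etale pullback, there is $m_0$ independent of $f$ such that
\[
H^i(Y,f^*(\omega\otimes A^{pm}))\longrightarrow H^i(Y,f^*(\omega\otimes A^m))
\]
is onto for $m\ge m_0$. Iterate, and apply Serre vanishing on $Y$.
\end{proof}

\section{A filling inequality for Ramanujan complexes}\label{s:fill}

The vertices of $\cB$ are the homothety classes of lattices in $F^n$. Each has a type in $\Z/n$, given by its volume. The affine Weyl group has simple reflections $s_i$, $i\in\Z/n$. For a face $\sigma$, let $W_\sigma$ be the finite group generated by those $s_i$ for which $i$ is not the type of a vertex of $\sigma$.

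In Section~\ref{s:var} we fix a divisor $I$ of large degree. In particular, each $1\ne\gamma\in\Gamma(I)$ will move each vertex a distance greater than $12d$. The group $\Gamma(I)$ preserves types. Put $X_0=\Gamma(I)\backslash\cB$. The main technical result is the following.

\begin{thm}\label{t:fill}
There is $c$ such that every congruence quotient $X=\Gamma\backslash\cB$ with $\Gamma\subseteq\Gamma(I)$ is $c$-fillable.
\end{thm}

Its proof uses arithmetic only through the next statement.

\begin{thm}\label{t:var}
To each such $X$ one can attach a projective variety $Y$, with a finite \'etale map to the variety $Y_0$ attached to $X_0$, and closed subsets $\cF_x\subseteq Z_x\subset Y$ for $x\in X(0)$, such that the following hold.
\begin{description}
\item[(A)] $Y$ is a local complete intersection of pure dimension $N$, where $N$ depends only on $d$.
\item[(B)] The preimage of $Z_{\bar x}\subset Y_0$ is the disjoint union of the $Z_x$ with $x$ over $\bar x$, and each of these maps isomorphically to $Z_{\bar x}$. If $Z_x$ meets $Z_{x'}$, then $\operatorname{dist}(x,x')\le4d$. The nerve of $\{\cF_x\}$ is $X$. Up to universal homeomorphism, $\cF_\sigma=\bigcap_{x\in\sigma}\cF_x$ is the flag variety with Weyl group $W_\sigma$, and the inclusions among these are the standard ones.
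\item[(C)] $Z=\bigcup_xZ_x$ is the common zero set of the pullbacks of $r=N-d$ fixed sections $h_1,\dots,h_r$ of an ample line bundle $A$ on $Y_0$.
\item[(D)] If a closed set $B\subset Y$ misses $\cF_x$ for all vertices $x$ of some chamber, then $\operatorname{codim}B>d$.
\end{description}
\end{thm}

\section{Proof of the main theorem}\label{s:proof}

We assume Theorem~\ref{t:fill}, and first remove the condition $\Gamma\subseteq\Gamma(I)$.

\begin{lemma}\label{l:desc}
There is $c$ such that every congruence quotient is $c$-fillable.
\end{lemma}

\begin{proof}
Let $X=\Gamma\backslash\cB$ and $\widetilde X=(\Gamma\cap\Gamma(I))\backslash\cB$. This is a Galois cover of $X$, with group $G$ of order at most $[\Gamma_0:\Gamma(I)]$. Write $\widetilde S$ for the preimage of $S$. There is a spectral sequence, natural in $S$,
\[
H^a\big(G,H^b(\widetilde X,\widetilde X_{\widetilde S};M)\big)\Longrightarrow H^{a+b}(X,X_S;M).
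\]
Apply Theorem~\ref{t:fill} to $\widetilde S$, and replace $S$ by the image of the resulting set. This multiplies $|S|$ by a bounded factor. It kills all terms with $b<d$, and it kills the pullback of each admissible class. So it moves each admissible class one step deeper in the filtration. After $d+1$ such steps the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The conclusion of Definition~\ref{d:fill} extends to all abelian $M$, with the same $S'$. Indeed, let a cocycle $\beta$ represent an admissible class. We may assume that $M$ is finitely generated. The image of $\beta$ in the finitely generated group $C^j(X,M)/\delta C^{j-1}(X,X_{S'};M)$ is divisible by every $m\geq1$, by the case of $M/mM$. So it is zero.

The degree of $X$ is bounded, so $\|\alpha\|$ is comparable to $|\operatorname{supp}\alpha|/|X(0)|$, with constants depending only on $q$ and $d$.

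For (1), let $S$ be the set of vertices of the faces in the support of $\delta\alpha$. If $|S|>|X(0)|/c$, then $\|\delta\alpha\|$ is bounded below, and all distances are at most $1$. Otherwise $\delta\alpha$ is admissible, so $\delta\alpha=\delta\gamma$ with $\gamma$ supported on faces that meet $S'$. Then $\alpha-\gamma$ is a cocycle and $\|\gamma\|=O(\|\delta\alpha\|)$.

For (2), a cocycle of degree $i<d$ is admissible. If its norm is small enough, it is therefore a coboundary.
\end{proof}

Corollary~\ref{c:main} follows from Theorem~\ref{t:overlap} and the definitions.

\section{The filling inequality: from the variety to the complex}\label{s:robust}

Here we deduce Theorem~\ref{t:fill} from Theorem~\ref{t:var}. Constants may depend on $X_0$ and $Y_0$, but not on $X$, $S$ or $M$. An \emph{enlargement} of $S$ is a set $S'\supseteq S$, independent of $M$, with $|S'|=O(|S|)$. We enlarge only boundedly many times. So if $|S|/|X(0)|$ is small enough, every set that occurs misses some chamber. The finite coefficient group $M$ is usually omitted.

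Replace $A$ and the $h_i$ by a common power. By Lemma~\ref{l:serre} we can arrange that $A$ is very ample on $Y_0$, and that for every $Y$ and every $\bar x\in X_0(0)$ the map
\begin{equation}\label{e:onto}
H^0(Y,A)\longrightarrow\bigoplus_{x\mapsto\bar x}H^0\big(Z_x^{(2)},A\big)
\end{equation}
is onto. Here $Z_x^{(2)}$ is defined by the square of the ideal of $Z_x$. Give $Z$ the scheme structure defined by $h_1,\dots,h_r$. Put
\[
Z_S=\bigcup_{x\notin S}Z_x,\qquad
V=\{s\in H^0(Y,A):s\text{ vanishes on the open subscheme }Z\setminus Z_S\text{ of }Z\}.
\]
Note that $h_i\in V$. Let $B$ be the closed set of points $y\in Y$ at which $V\to A/\mathfrak m_y^2A$ is not onto.

\begin{lemma}\label{l:sec}
There is an enlargement $S'$ of $S$ with $B\cap Z_{S'}=\emptyset$. Hence $\operatorname{codim}B>d$.
\end{lemma}

\begin{proof}
Take a primary decomposition of the scheme $Z$ in $Y_0$. Each of its pieces is supported in some $Z_{\bar x}$, so by (B) its preimage in $Y$ is a disjoint union of copies of it. A copy that meets $Z\setminus Z_S$ is supported in some $Z_x$ with $x\in S$. There are $O(|S|)$ such copies, and a section that vanishes on all of them lies in $V$. So $V$ has codimension $O(|S|)$ in $H^0(Y,A)$.

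Let $S'$ consist of $S$ and of all $x$ for which $V\to H^0(Z_x^{(2)},A)$ is not onto. Since \eqref{e:onto} is onto, at most $\operatorname{codim}V$ vertices of the second kind lie over each $\bar x$. Thus $|S'|=O(|S|)$. If $x\notin S'$, then $B\cap Z_x=\emptyset$, because $A$ is very ample on $Y_0$. The last claim follows from (D).
\end{proof}

\begin{proposition}[Robust Lefschetz theorem]\label{p:robust}
For $j\le d$ the map $H^j(Y,Z_S)\to H^j(Y,Z_{S'})$ is zero.
\end{proposition}

\begin{proof}
On $Y^\circ=Y\setminus B$, the system $V$ defines an unramified map $\psi^\circ$ to $\PP=\operatorname{Proj}\operatorname{Sym}V$. Let $\widetilde Y\subset Y\times\PP$ be the closure of its graph, with projections $\pi$ and $\psi$. Let $U\subset\PP$ be the complement of $\{h_1=\dots=h_r=0\}$, and put $E=\widetilde Y\setminus\psi^{-1}U$.

We claim that $\pi(E)\subseteq Z_S$. Near a point $y\notin Z_S$, each $s\in V$ can be written as $\sum f_ih_i$ with $f_i$ regular. The same relation then holds on $\widetilde Y$ between the homogeneous coordinates $s,h_1,\dots,h_r$. So the $h_i$ cannot all vanish at a point over $y$.

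We also have $Z_{S'}\subseteq E\cap Y^\circ$. Therefore the restriction $H^j(Y,Z_S)\to H^j(Y^\circ,Z_{S'})$ factors as
\[
H^j(Y,Z_S)\to H^j(\widetilde Y,E)=H^j_c(U,R\psi_*M)\to H^j_c(U,R\psi^\circ_*M)
\to H^j(Y^\circ,E\cap Y^\circ)\to H^j(Y^\circ,Z_{S'}).
\]
The equality is proper base change. For $j\le N-r=d$ the middle group is zero, by (A) and Lemma~\ref{l:lef}(2). Finally, $B$ is disjoint from $Z_{S'}$, so the kernel of $H^j(Y,Z_{S'})\to H^j(Y^\circ,Z_{S'})$ is the image of $H^j_B(Y)$. For $j\le d$ this is zero, by Lemma~\ref{l:lef}(1).
\end{proof}

Put $\cF=\bigcup_x\cF_x$ and $\cF_S=\bigcup_{x\notin S}\cF_x$. The closed cover $\{\cF_x\}$ has nerve $X$, so it gives a map $H^j(X,X_S)\to H^j(\cF,\cF_S)$.

\begin{lemma}\label{l:flag}
For a suitable enlargement $S'$, every admissible class $\beta\in H^j(X,X_S)$ vanishes in $H^j(\cF,\cF_{S'})$.
\end{lemma}

\begin{proof}
Let $P\supseteq X$ be the complex whose faces are the sets of vertices of diameter at most $4d$. By (B) it contains the nerve of $\{Z_x\}$. It is the quotient by $\Gamma$ of the analogous complex $P(\cB)$. The group $\Gamma(I)$ acts freely on the faces of $P(\cB)$, with finitely many orbits, and $\cB$ is contractible. So there is an equivariant chain retraction $C_*(P(\cB))\to C_*(\cB)$, and it moves supports a bounded distance. For a neighbourhood $S_1$ of $S$ of bounded radius we obtain maps
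\[
H^j(X,X_S)\to H^j(P,P_{S_1})\to H^j(Z,Z_{S_1})\to H^j(\cF,\cF_{S_1}),
\]
whose composite is the natural one. Let $\beta_Z\in H^j(Z,Z_{S_1})$ be the image of $\beta$.

Consider the exact sequence $H^j(Y,Z_{S_1})\to H^j(Z,Z_{S_1})\to H^{j+1}(Y,Z)$. If $j<d$, the last group is zero by Lemma~\ref{l:lef}(3). If $j=d$, the last map factors through $H^d(Z)$, where $\beta_Z$ vanishes by admissibility. In both cases $\beta_Z$ lifts to $H^j(Y,Z_{S_1})$. Now apply Proposition~\ref{p:robust} to $S_1$.
\end{proof}

To return from $\cF$ to $X$ we need one combinatorial fact. For a set $T$ of types, let $X^T$ be the subcomplex spanned by the vertices with type in $T$.

\begin{lemma}\label{l:type}
Let $a<|T|-1$. An $a$-cocycle of $X^T$ supported on faces that meet $S$ extends to a cocycle of $X$ supported on faces that meet the $d$-neighbourhood of $S$.
\end{lemma}

\begin{proof}
Add the missing types one at a time. The link of a new vertex is a type-selected subcomplex of a spherical building, with at least $|T|$ types. It has no reduced cohomology below degree $|T|-1$ \cite{Bj}. So the cocycle is a coboundary on this link, and extends over the cone. If the new vertex is not adjacent to $S$, the cocycle is zero on the link, and we extend it by zero. Then add to $S$ its neighbours and continue.
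\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fill}]
We show by induction on $j\le d$ that some enlargement kills all admissible classes of degree $j$. Use the Mayer--Vietoris spectral sequence, natural in $S$,
\[
E_1^{a,b}(S)=\bigoplus_{\sigma\in X(a),\ \sigma\cap S\ne\emptyset}H^b(\cF_\sigma)\Longrightarrow H^{a+b}(\cF,\cF_S).
\]
Its bottom row is $E_2^{a,0}(S)=H^a(X,X_S)$.

Let $M'$ be the prime-to-$p$ part of $M$. For $b>0$, pairing with Schubert varieties identifies $H^b(\cF_\sigma,M)$ with the $M'$-valued functions on the elements $u\in W_\sigma$ of length $b/2$. The $p$-part does not contribute, since the structure sheaf of a flag variety has no higher cohomology. The restriction maps are restrictions of functions. Hence
\[
E_2^{a,b}(S)=\bigoplus_u H^a\big(X^{T(u)},X^{T(u)}_S;M'\big),
\]
where $u$ has length $b/2$, and $T(u)$ is the set of $i$ such that $s_i$ does not occur in $u$.

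Suppose that $a+b=j-1$ and $b>0$. Then $a<j$, and $a\le d-1-b<d-b/2\le|T(u)|-1$. By Lemma~\ref{l:type} and the induction hypothesis, every small set $S$ has an enlargement $S^+$ such that
\begin{equation}\label{e:kill}
E_2^{a,b}(S)\to E_2^{a,b}(S^+)\ \text{ is zero whenever }a+b=j-1,\ b>0.
\end{equation}

Let $\beta\in E_2^{j,0}(S)$ be admissible. By Lemma~\ref{l:flag}, after an enlargement it is zero in $E_\infty^{j,0}(S)$. Suppose that it is zero in $E_{m+1}^{j,0}(S)$, where $2\le m\le j$. Then in $E_m^{j,0}(S)$ it is the differential of an element of $E_m^{j-m,m-1}(S)$. By \eqref{e:kill} it is zero in $E_m^{j,0}(S^+)$. After at most $j$ such steps it is zero in $E_2^{j,0}$.
\end{proof}

\section{The variety: construction}\label{s:var}

It remains to prove Theorem~\ref{t:var}. Let $C$ be the curve with function field $K$. Extend $\cO$ to a maximal order $\cD$ on $C$, with completion $M_n(\F_q[[t]])$ at $v$. For a $k$-scheme $T$, let $\Fr$ be the $q$-Frobenius of $T$, acting on $C\times T$.

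Let $E$ be a locally free right $\cD$-module of rank one on $C\times T$. By Morita equivalence its completion at $v$ is $\Lambda_0^{\oplus n}$, for a lattice $\Lambda_0$ of rank $n$ over $\cO_T[[t]]$. Let $\mathrm{Sh}_J$ be the reduced moduli stack of the following data:
\begin{itemize}
\item such a module $E$, of the same degree as $\cD$;
\item a $\cD$-linear isomorphism $\tau:\Fr^*E\to E$ outside $v$, such that the induced $\Fr$-linear map $\varphi$ on $\Lambda_0[1/t]$ has unit determinant and satisfies $\varphi\Lambda_0\subseteq t^{-2}\Lambda_0$;
\item a trivialization of $E$ along $J$, compatible with $\tau$;
\item an extension of $\Lambda_0$ to a full chain $\cdots\subset\Lambda_0\subset\Lambda_1\subset\cdots$ with $\Lambda_{i+n}=t^{-1}\Lambda_i$.
\end{itemize}
Write $E_i$ for the modification of $E$ at $v$ given by $\Lambda_i$.

The first three items form a $\cD$-shtuka of level $J$ with one leg, at $v$. It is bounded by the coweight $(2n-2,-2,\dots,-2)$ or its dual, according to convention. If $I\mid J$, then $\mathrm{Sh}_J\to\mathrm{Sh}_I$ is a finite \'etale torsor under the kernel of $(\cO/J\cO)^\times\to(\cO/I\cO)^\times$. We quote two results.

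\emph{Properness.} Lau's criterion \cite[Theorem A]{La} concerns the Deligne--Mumford stack of bounded $\cD$-shtukas of fixed degree, with legs at split places. It says that the stack is proper if, for each $0<m<n$, the left side of \eqref{e:ram} exceeds the corresponding partial sum of the bound. See also \cite{CKP}. Our partial sums are at most $2(n-1)$, so $\mathrm{Sh}_J$ is proper.

\emph{Local structure.} The stack of shtukas is \'etale locally isomorphic to the corresponding Schubert variety in the affine Grassmannian \cite{Va,AH}. Ours is the variety of sublattices of colength $2n$ in a fixed lattice. It has dimension $2n(n-1)$. Sending a sublattice to the action of $t$ on the quotient shows that it is smoothly equivalent to an open subset of the nilpotent cone of $\mathfrak{gl}_{2n}$. That cone is a complete intersection, and for $\ell\neq p$ its intersection complex over $\Q_\ell$ is a shifted constant sheaf \cite{Lu,BM}. So $\mathrm{Sh}_J$ is a local complete intersection of pure dimension
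\[
N=2n(n-1)+\tbinom n2,
\]
and its dualizing complex over $\Q_\ell$ is $\Q_\ell[2N]$. We ignore Tate twists.

In $\operatorname{Pic}(\mathrm{Sh}_J)\otimes\Q$, written additively, put
\[
\chi_i=\Lambda_i/\Lambda_{i-1},\qquad L_i=-\tfrac1n\det R\Gamma(C,E_i),\qquad L=L_0+\dots+L_{n-1}.
\]
Then $\chi_i=L_{i-1}-L_i$. The line bundle $\det(\Lambda_0/t\Lambda_0)$ is torsion, since $\varphi$ identifies it with its $q$-th power. So $\chi_i$ and $L_i$ depend only on $i$ modulo $n$.

\begin{lemma}\label{l:ample}
If $\deg I$ is large, then $\mathrm{Sh}_I$ is a projective variety and $L$ is ample.
\end{lemma}

\begin{proof}
The bundles $E_0,\dots,E_{n-1}$ lie in a bounded family that does not depend on $I$. Choose $a$ such that each $E_i(av)$ is globally generated and has no $H^1$. For $\deg I$ large, the level structure embeds $V_i=H^0(C,E_i(av))$ in a fixed vector space. This gives a map from $\mathrm{Sh}_I$ to a product of Grassmannians, under which the Pl\"ucker class pulls back to $nL$. It also shows that the objects have no automorphisms. By properness, it remains to check that the map is injective on points.

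Let $E$ and $E'$ have the same spaces $V_i$. The kernel of $V_0\otimes\cO_C\to E(av)$ maps to $E'(av)$, and this map vanishes along $I$. By boundedness it is zero when $\deg I$ is large. So $E\cong E'$, compatibly with the level structures. This isomorphism commutes with $\cD$ and $\tau$ along $I$, hence everywhere, again by boundedness. It respects the chains because it respects the $V_i$.
\end{proof}

Fix such an $I$, large enough for the displacement condition of Section~\ref{s:fill}. For $\Gamma(J)\subseteq\Gamma\subseteq\Gamma(I)$ with $I\mid J$, let $\mathrm{Sh}_\Gamma$ be the quotient of $\mathrm{Sh}_J$ by $\Gamma/\Gamma(J)$. It is finite \'etale over $\mathrm{Sh}_I$.

A point is \emph{basic} if all slopes of $\varphi$ are zero. The next lemma is the argument of \cite[Proposition 2.17]{RZ}.

\begin{lemma}\label{l:basic}
A point is basic if and only if $\Lambda^\natural=\sum_{j\ge0}\varphi^j\Lambda_0$ lies in $t^{-2d}\Lambda_0$. In that case $\varphi\Lambda^\natural=\Lambda^\natural$. The condition is closed, and needs to be checked only for boundedly many $j$.
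\end{lemma}

\begin{proof}
Since $\varphi$ preserves volume, the point is basic exactly when $\Lambda^\natural$ is a lattice, and then $\varphi\Lambda^\natural=\Lambda^\natural$. The images of the partial sums in $\Lambda^\natural/t\Lambda^\natural$ are non-zero, and increase strictly until they fill this $n$-dimensional space. By Nakayama's lemma, $\Lambda^\natural=\sum_{j\le d}\varphi^j\Lambda_0\subseteq t^{-2d}\Lambda_0$. For the last claim, partial sums that stay in $t^{-2d}\Lambda_0$ stabilize within $2dn$ steps.
\end{proof}

We now define the sets in (B). Let $\widetilde Z$ be the set of chains $\Lambda_\bullet$ in $k((t))^n$ such that $\Lambda_0$ has the standard volume and $\Fr\,\Lambda_0\subseteq t^{-2}\Lambda_0$. The $\Fr$-stable lattices are those coming from $F^n$. For a vertex $x$ of $\cB$, put
\begin{align*}
\widetilde Z_x&=\{\Lambda_\bullet\in\widetilde Z:\Lambda_0\subseteq\Lambda\subseteq t^{-2d}\Lambda_0\text{ for some lattice }\Lambda\text{ in the class }x\},\\
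\widetilde\cF_x&=\{\Lambda_\bullet\in\widetilde Z:\text{some }\Lambda_i\text{ is in the class }x\}.
\end{align*}
These are projective varieties, and $\widetilde\cF_x\subseteq\widetilde Z_x$. By Lemma~\ref{l:basic} the $\widetilde Z_x$ cover $\widetilde Z$. If $\widetilde Z_x$ meets $\widetilde Z_{x'}$, then $\operatorname{dist}(x,x')\le4d$.

If $\Lambda_i$ is $\Fr$-stable and $0\le i<n$, then $\Fr\,\Lambda_0\subseteq\Lambda_i\subseteq t^{-1}\Lambda_0$ holds automatically. So $\widetilde\cF_x$ is the whole flag variety of $\Lambda_i/t\Lambda_i$. The $\Fr$-stable members of a chain form a face of $\cB$. Hence the nerve of $\{\widetilde\cF_x\}$ is $\cB$, and the intersection over a face $\sigma$ is the flag variety with Weyl group $W_\sigma$.

Modify the trivial shtuka $\cD\otimes k$ at $v$ according to a chain in $\widetilde Z$. This gives a point of $\mathrm{Sh}_J$, algebraically in the chain. An isomorphism between two such points commutes with $\Fr$, so it is an element of $\Gamma(J)$. We obtain an injection
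\[
\Gamma\backslash\widetilde Z\hookrightarrow\mathrm{Sh}_\Gamma(k).
\]
Let $Z$, $Z_x$ and $\cF_x$ be the images of $\widetilde Z$, $\widetilde Z_x$ and $\widetilde\cF_x$. By the displacement condition, the $\Gamma(I)$-translates of $\widetilde Z_x$ are disjoint. Property (B) follows.

By Lemma~\ref{l:basic}, every basic point is a bounded modification at $v$ of an object for which $\tau$ is an isomorphism everywhere. Such an object descends to a $\cD$-module with level structure over $\F_q$. There are finitely many of these up to twisting by $v$. Each gives a closed set, defined in the same way as $Z$, and two such sets are equal or disjoint. So \emph{$Z$ is open and closed in the basic locus of $\mathrm{Sh}_\Gamma$.}

\section{The variety: Hasse invariants}\label{s:hasse}

\begin{proposition}\label{p:eq}
The basic locus of $\mathrm{Sh}_I$ is the common zero set of $N-d$ sections of an ample line bundle $A$.
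\end{proposition}

We need two lemmas. View the affine Weyl group as a group of permutations $w$ of $\Z$ with $w(i+n)=w(i)+n$. Two chains $\Lambda_\bullet,\Lambda'_\bullet$ are \emph{in position $w$} if there are vectors $e_j$, with $e_{j+n}=t^{-1}e_j$, such that $\Lambda_i$ is spanned by the $e_j$ with $j\le i$, and $\Lambda_i'$ by the $e_{w(j)}$ with $j\le i$. Let $\mathcal T\subseteq\operatorname{Pic}(\mathrm{Sh}_I)\otimes\Q$ be the span of the $L_i$.

\begin{lemma}\label{l:pl}
Let $m\ge1$ and $Q=q^m$. Let $\Sigma\subseteq\mathrm{Sh}_I$ be the reduced locus on which the position of $(\Lambda_\bullet,\varphi^m\Lambda_\bullet)$ is at most $w$ in the Bruhat order. There are line bundles with classes $P_0,\dots,P_{n-1}\in\mathcal T$, and sections $p_i$ of them over $\Sigma$, such that:
\begin{enumerate}
\item $\prod p_i$ is non-zero exactly where the position equals $w$;
\item the $P_i$ span $\mathcal T$;
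\item if $Q-1>2\max_i|w(i)-i|$, then $L$ is a combination of the $P_i$ with positive coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda_i'=\varphi^m\Lambda_i$, and take $b\gg0$. Over $\Sigma$, the leading Pl\"ucker coordinate of $\Lambda'_i$ with respect to $\Lambda_\bullet$ is a map
\[
p_i:\det(\Lambda_i'/\Lambda_{-b})\longrightarrow\bigotimes_{j>-b,\ w^{-1}(j)\le i}\chi_j .
\]
At a point of position $w'\le w$, it is non-zero exactly when $w'(\Z_{\le i})=w(\Z_{\le i})$. This gives (1).

The modification of $E$ given by $\Lambda_i'$ is $(\Fr^m)^*E_i$. Comparing determinants of cohomology gives $\det(\Lambda_i'/\Lambda_{-b})=\det(\Lambda_i/\Lambda_{-b})-(Q-1)L_i$. So the class of $p_i$ is
\[
P_i=(Q-1)L_i+\sum_{j\in\Z}\big(\mathbf 1_{w^{-1}(j)\le i}-\mathbf 1_{j\le i}\big)\chi_j .
\]
Let $a\in\Q$, let $\varepsilon:\Z\to\Q$ be $n$-periodic, and put $a_i=a+\varepsilon(i+1)-\varepsilon(i)$. Summation by parts gives
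\[
\sum_{i\bmod n}a_iP_i=(Q-1)aL+\sum_{j\bmod n}\Big(Q\varepsilon(j)-\varepsilon(w^{-1}j)+a\,(j-w^{-1}j)\Big)\chi_j .
\]
The operator $\varepsilon\mapsto Q\varepsilon-\varepsilon\circ w^{-1}$ is invertible, and its inverse has norm at most $1/(Q-1)$ in the supremum norm. Since $L$ and the $\chi_j$ span $\mathcal T$, this proves (2). For (3), take $a=1$ and choose $\varepsilon$ so that the last sum vanishes. Then $|\varepsilon|<1/2$, so all $a_i>0$.
\end{proof}

The bound on $\varphi$ gives a constant $c_0$, depending only on $n$, with $\Lambda_{i-c_0}\subseteq\varphi\Lambda_i\subseteq\Lambda_{i+c_0}$ for all $i$. So every position $w$ of $(\Lambda_\bullet,\varphi^m\Lambda_\bullet)$ satisfies $|w(i)-i|\le c_0m$. Fix $m$ with $q^m-1>2c_0m$. Then (3) applies to all these positions. This is why no assumption on $q$ is needed.

Next we parametrize the local data $(\Lambda_\bullet,\varphi)$. Let $\mathfrak g=M_n(k[[t]])$. Let $H\subset GL_n(k[[t]])$ be the stabilizer of the standard chain, and $H_e=1+t^e\mathfrak g$. In a basis adapted to the chain we have $\varphi=b\,\Fr$, where $b\in t^{-2}\mathfrak g$ has unit determinant. Let $\fL$ be the variety of cosets $bH_e$ of all such $b$. Take $e$ so large that $bH_e$ determines the position of $(\Lambda_\bullet,\varphi^m\Lambda_\bullet)$, and whether $\varphi$ is basic.

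A change of basis acts on $\fL$ by $b\mapsto gb\,\Fr(g)^{-1}$, $g\in H$. The action factors through the connected solvable group $\overline H=H/H_{e'}$, for $e'\ge e+2n$. We obtain a morphism $\mathrm{Sh}_I\to[\fL/\overline H]$. The map $b\mapsto b\Lambda_\bullet$ makes $\fL$ an $H/H_e$-torsor over a projective variety of dimension $N$. So, with $\kappa=\dim H/H_e$, we have $\dim\fL=\kappa+N$.

The next estimate is the source of the number $d$. It is a form of the dimension formula for central leaves, and the computation follows \cite[\S4]{GHKR}.

\begin{lemma}\label{l:orbit}
Every non-basic $\overline H$-orbit in $\fL$ has dimension at least $\kappa+n$.
\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_n$ be the slopes of $b\,\Fr$. Their sum is zero, and the positive ones add up to an integer $z\ge1$. The operator $\Phi(g)=b\,\Fr(g)b^{-1}$ on $M_n(k((t)))$ has slopes $\nu_i-\nu_j$. The sum of the absolute values of its negative slopes is
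\[
s=\sum_{i<j}|\nu_i-\nu_j|\ \ge\sum_{\nu_i>0\ge\nu_j}(\nu_i-\nu_j)=nz\ge n .
\]
Put $\mathfrak a=bt^e\mathfrak gb^{-1}$ and $\mathfrak c=t^{e'}\mathfrak g$. Both $\mathfrak c$ and $\Phi\mathfrak c$ lie in $\mathfrak a$. An element $g\in H$ fixes $bH_e$ exactly when $(\Phi-1)g\in\mathfrak a$.

By the Dieudonn\'e--Manin classification, there is a lattice $\mathfrak m=\mathfrak m_-\oplus\mathfrak m_0\oplus\mathfrak m_+$, split according to the signs of the slopes, with $\Phi\mathfrak m_-\supseteq\mathfrak m_-$, $\Phi\mathfrak m_0=\mathfrak m_0$ and $\Phi\mathfrak m_+\subseteq\mathfrak m_+$. Scale it so that it contains $\mathfrak g$ and $\mathfrak a$. Geometric series on $\mathfrak m_\pm$, and Lang's theorem on $\mathfrak m_0$, show that $\Phi-1$ maps $\mathfrak m$ onto $\mathfrak m'=\Phi\mathfrak m_-\oplus\mathfrak m_0\oplus\mathfrak m_+$. Also $\dim\mathfrak m'/\mathfrak m=s$.

So $\Phi-1:\mathfrak m/\mathfrak c\to\mathfrak m'/\mathfrak a$ is a surjection of algebraic groups. Its kernel has dimension $\dim\mathfrak a/\mathfrak c-s=\dim H_e/H_{e'}-s$, and contains the stabilizer of $bH_e$ in $\overline H$ as a subvariety. Hence the orbit has dimension at least $\kappa+s$.
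\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:eq}]
Let $\fL^{\rm bas}\subset\fL$ be the basic locus. We construct closed invariant sets
\[
\fL=\fS_N\supseteq\fS_{N-1}\supseteq\dots\supseteq\fS_d\supseteq\fL^{\rm bas},
\qquad\dim(\fS_j\setminus\fL^{\rm bas})\le\kappa+j .
\]
Their reduced preimages $\Sigma_j\subseteq\mathrm{Sh}_I$ will have the property that $\Sigma_{j-1}$ is cut out in $\Sigma_j$ by one global section of a positive multiple of $L$. Since $n=d+1$, Lemma~\ref{l:orbit} forces $\fS_d=\fL^{\rm bas}$. Suitable powers of the $N-d$ sections then prove the proposition.

Suppose that $\fS_j$ is given. Let $\fS$ be an irreducible component of it that does not lie in $\fL^{\rm bas}$. It is invariant, since $\overline H$ is connected. Let $\partial\fS$ be its intersection with the union of $\fL^{\rm bas}$ and the other components.

The Pl\"ucker bundle of the chain $b\Lambda_\bullet$ is ample on $\fL$, being the pullback of an ample bundle by an affine map. It is $\overline H$-equivariant if $e'$ is large. For a high power of it, the sections over $\fS$ that vanish on $\partial\fS$ form a non-zero rational representation of $\overline H$. By the Lie--Kolchin theorem this contains an eigenvector $f$. Characters of $\overline H$ correspond to combinations of the $\chi_i$. So on the reduced preimage $\Sigma$ of $\fS$, the vector $f$ defines a section of a line bundle whose class $[f]$ lies in $\mathcal T$.

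Let $w$ be the generic position of $(\Lambda_\bullet,\varphi^m\Lambda_\bullet)$ on $\fS$. By Lemma~\ref{l:pl}(2),(3), for $a$ large we have $aL=[f]+\sum a_iP_i$ with rational $a_i>0$. So a power of $f\prod p_i^{a_i}$ is a section over $\Sigma$ of a positive multiple of $L$. Its zero set is the preimage of
\[
\fS'=\{f=0\}\cup\{\text{position}\ne w\},
\]
which is a proper closed invariant subset of $\fS$ containing $\partial\fS$.

This section vanishes where $\Sigma$ meets the rest of $\Sigma_j$, so a power of it extends by zero to $\Sigma_j$. Bring the sections for the different components $\fS$ to a common degree, and add them. By Serre vanishing, a power of the sum extends to the projective variety $\mathrm{Sh}_I$. Its zero set in $\Sigma_j$ is the preimage of $\fS_{j-1}=\fL^{\rm bas}\cup\bigcup_{\fS}\fS'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:var}]
By Proposition~\ref{p:eq} and Lemma~\ref{l:lef}(3), the connected components of $\mathrm{Sh}_\Gamma$ correspond bijectively to those of its basic locus. Let $Y\subseteq\mathrm{Sh}_\Gamma$ be the open and closed subvariety whose basic locus is $Z$. Then (A), (B) and (C) hold.

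For (D), let $B\subseteq Y$ be irreducible of codimension $c\le d$. We must show that every chamber has a vertex $x$ with $B\cap\cF_x\ne\emptyset$. Since the dualizing complex of $Y$ is $\Q_\ell[2N]$, there is a cycle class $[B]\in H^{2c}(Y,\Q_\ell)$, supported on $B$. Its pairing with $L^{N-c}\cap[Y]$ is the degree of $B$, which is positive.

Let $Y_{\le j}$ be the closed set on which the position of $(\Lambda_\bullet,\varphi\Lambda_\bullet)$ has length at most $j$. Then $Y_{\le N}=Y$. By Lemma~\ref{l:pl}(1),(2) with $m=1$, the class $L$ is zero on $Y_{\le j}\setminus Y_{\le j-1}$. So intersecting with $L$ takes a cycle on $Y_{\le j}$ to one on $Y_{\le j-1}$, up to rational equivalence with $\Q$-coefficients. Thus $L^{N-c}\cap[Y]$ is represented by a cycle on $Y_{\le c}$.

An element of length at most $d$ omits some $s_i$, and then $\varphi\Lambda_i=\Lambda_i$. Hence $Y_{\le c}\subseteq\bigcup_x\cF_x$. It follows that $[B]$ pairs non-trivially with a $c$-dimensional Schubert variety in some $\cF_x$. We may take this Schubert variety to be based at a chamber of $X$.

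For a chamber $\sigma$ of $X$ and a word $\mathbf i=(i_1,\dots,i_c)$, let $G(\sigma,\mathbf i)$ be the Bott--Samelson variety. It parametrizes sequences of chains in $k((t))^n$ that start at a lift of $\sigma$, and in which the $a$-th step changes only the lattices with index $i_a$ modulo $n$. Since $\mathbf i$ omits a letter, the last chain defines a map $G(\sigma,\mathbf i)\to\cF_x$ for some $x\in\sigma$. We have shown that $[B]$ pairs non-trivially with some $G(\sigma,\mathbf i)$. So it suffices to prove that the class of $G(\sigma,\mathbf i)$ in $H_{2c}(Y,\Q_\ell)$ does not depend on $\sigma$.

Let $\sigma$ and $\sigma'$ differ only in their vertices of type $i$. The variety $G(\sigma,(i,\mathbf i))$ is a fibre bundle over $\PP^1$, and $G(\sigma,\mathbf i)$ and $G(\sigma',\mathbf i)$ are two of its fibres. We check that its last chain $\Lambda_\bullet$ always lies in $\widetilde Z$, so that the whole family maps to $Y$.

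If the word $(i,\mathbf i)$ omits a letter, then some $\Lambda_j$ is $\Fr$-stable, and we saw that this is enough. Otherwise, having length at most $n$, the word uses each letter exactly once. Then the lattice of index $0$ is changed only once. So $t\Lambda\subseteq\Lambda_0\subseteq t^{-1}\Lambda$, where $\Lambda$ is the $\Fr$-stable lattice of index $0$ in $\sigma$. Therefore $\Fr\,\Lambda_0\subseteq t^{-1}\Lambda\subseteq t^{-2}\Lambda_0$.

Thus adjacent chambers give the same class. Any two chambers of $X$ are joined by a gallery, and (D) follows.
\end{proof}

\end{document}
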